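\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hn}{\mathcal{H}^1}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\n}{\mathbf{n}}
\newcommand{\lo}{\preccurlyeq}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{\bf Planar domains whose Dirichlet eigenfunctions and Neumann traces are quantum uniquely ergodic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every smooth simply connected bounded planar domain can be approximated in the $\mathcal C^1$ topology by domains on which the whole sequence of Dirichlet eigenfunctions equidistributes in phase space, and the whole sequence of Neumann traces equidistributes on the boundary. These domains are almost all realizations of an explicit random perturbation of the boundary. The operator is the Euclidean Laplacian, and no choice of eigenbasis is involved. In particular, the quantum unique ergodicity assumptions made by Privat, Tr\'elat and Zuazua in optimal observation problems hold on a dense set of such domains. The proof combines Rellich identities, complex displacements of the boundary and a comparison with a model from free probability.
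\end{abstract}

\noindent\textbf{Keywords:} quantum unique ergodicity, Neumann traces, random domains, Rellich identity, boundary observability.

\medskip
\noindent\textbf{AMS classification:} 58J51, 35P20, 60B20, 93B07.

\section{Introduction}

\subsection{Motivation}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain with outward normal $\nu$. Let $(\phi_j)$ be an orthonormal basis of real Dirichlet eigenfunctions, $-\Delta\phi_j=\lambda_j\phi_j$, and consider the boundary measures
$$\mu_j=\frac1{\lambda_j}\Big(\frac{\partial\phi_j}{\partial\nu}\Big)^2d\Hn .$$
Privat, Tr\'elat and Zuazua \cite{PTZ} study the maximization of $J_\infty(a)=\inf_j\int a\,d\mu_j$ over bounded densities with prescribed integral. When $a$ is the characteristic function of a set of sensors, $J_\infty(a)$ is a randomized observability constant for the wave equation. The difficulty lies in the high frequencies, and their no-gap theorem assumes that
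\begin{equation}\tag{QUEB}
\mu_j\rightharpoonup\frac1{|\Omega|}\,d\Hn\qquad\text{as }j\to\infty .
\end{equation}
They ask which domains have this property. The only example they propose is the disk. Even there one must use complex eigenfunctions, since the real ones with angular momentum $1$ give densities proportional to $\cos^2(\varphi-\varphi_0)$.

The interior theory \cite{PTZ16} relies in the same way on the equidistribution of $\phi_j^2\,dx$. The phase space form of this property is \emph{quantum unique ergodicity}: with $h_j=\lambda_j^{-1/2}$ and $\phi_j$ extended by zero,
\begin{equation}\tag{QUE}
\langle a(x,h_jD)\phi_j,\phi_j\rangle\longrightarrow\frac1{2\pi|\Omega|}\int_\Omega\int_{\mathbb S^1}a(x,\xi)\,d\xi\,dx\qquad\forall a\in\mathcal C_c^\infty(\R^2\times\R^2).
\end{equation}

For ergodic billiards, both limits hold along a subsequence of density one \cite{GL,ZZ,HZ,Burq}. Exceptional eigenfunctions do occur, as shown by Hassell \cite{Hassell} and by Li and Zworski \cite{LZ}. On negatively curved manifolds, QUE was conjectured by Rudnick and Sarnak \cite{RS}. It was proved for Hecke eigenfunctions on arithmetic surfaces by Lindenstrauss \cite{Lin}; see \cite{Non} for a recent survey. For Euclidean domains, the closest result is that of Chatterjee and Galkowski \cite{CG}, who obtain QUE after a small nonlocal perturbation of the operator. Billiards with random boundaries have been studied in physics \cite{FS}. To our knowledge, no planar domain was known to satisfy (QUE), nor to satisfy (QUEB) for every real eigenbasis.

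\subsection{Statement of the results}

\begin{thmA}
Let $\Omega_0\subset\R^2$ be a smooth, bounded, simply connected domain. Arbitrarily close to $\Omega_0$ in the $\mathcal C^1$ topology, there are domains of class $\mathcal C^1$ on which every orthonormal basis of real Dirichlet eigenfunctions satisfies {\rm(QUE)} and {\rm(QUEB)}.
\end{thmA}

The complete version, Theorem \ref{main}, says that this holds almost surely for an explicit random domain. It has the following consequence for the design of sensors, in which the uniform boundedness assumption (UB) of \cite{PTZ} is not needed.

\begin{corB}
Let $\Omega$ be a domain given by Theorem A.
\begin{enumerate}
\item For every nonempty open arc $\Gamma\subset\partial\Omega$, one has $J_\infty(\mathbf 1_\Gamma)>0$.
\item Let $M>0$ and $L\in(-1,1)$. Assume that some Rellich density $\frac{LM\Hn(\partial\Omega)}{2|\Omega|}\langle x-x_0,\nu\rangle$ takes its values in $[-M,M]$. Then the supremum of $J_\infty(a)$, over step functions $a$ with values $\pm M$ and mean $LM$, equals $LM\Hn(\partial\Omega)/|\Omega|$.
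\end{enumerate}
\end{corB}

The proof uses no ergodic property of the billiard flow. At each frequency, three features of the boundary act together.
\begin{itemize}
\item \emph{Deterministic bumps} cast shadows, so that few rays meet the boundary almost tangentially.
\item \emph{Random displacements of long arcs} randomize the phases of the other rays. A wave emitted from a boundary point then never refocuses.
\item \emph{Random bumps smaller than the wavelength} scatter in all directions. In the absence of refocusing, an entropy inequality forces every eigenfunction to reach the boundary isotropically.
\end{itemize}
Isotropy at the boundary and the Rellich identity then determine the semiclassical measure.

The main external tool is the intrinsic freeness theorem of Bandeira, Boedihardjo and van Handel \cite{BBH}, used with a linearization in the spirit of \cite{HT}. The Fock space computation is related to \cite{Lehner}. Matrix concentration was applied to weak random potentials by Black, Drogin and Hern\'andez \cite{BDH}. Our boundary layer multipliers are akin to those of \cite{CWM}, and complex displacements are a form of perfectly matched layer \cite{Ber}. The last step uses Fourier series in the direction variable, as in \cite{GK,Han}.

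\subsection{Structure of the article}

Section \ref{s2} defines the domain and gives deterministic estimates. Section \ref{s3} proves the absence of refocusing, and Section \ref{s4} proves isotropy. The main results are deduced in Section \ref{s5}. Section \ref{s6} lists what remains open.

\section{The random domain}\label{s2}

\subsection{Construction and main theorem}

Let $\gamma_0:\R/\mathbb Z\to\R^2$ be a regular parametrization of $\partial\Omega_0$, with inward unit normal $n_0$. Let $\chi(x)=e^{-1/(1-x^2)}\mathbf 1_{|x|<1}$ and $\Theta(x)=(1-x^2)_+^2$. Let $\kappa>0$ be a small absolute constant, fixed in Section \ref{s33}. Set
$$\sigma_j=2^{-j^2},\quad d_j=2^{-2^j},\quad p_j=j4^{-j},\qquad \eps_k=\sigma_{j+10},\quad s_k=\sigma_j^\kappa\quad\text{for }2^j\le k<2^{j+1},$$
and define the $1$-periodic functions
\begin{gather*}
F_j(x)=\sigma_jp_jd_j\sum_n\Theta\Big(\frac{x-nd_j}{p_jd_j}\Big),\qquad
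f_k(x)=\eps_ks_k2^{-k}\sum_ng_{k,n}\,\chi\Big(\frac{2^kx-n}{s_k}\Big),\\
D_k(x)=4^{-k}\sum_n\mathbf g_{k,n}\,\chi(2^kx-n).
\end{gather*}
The coefficients $g_{k,n}\in\R$ and $\mathbf g_{k,n}\in\R^2$, indexed by $n$ modulo $2^k$, are independent standard Gaussians conditioned to have modulus at most $k$. Let $\Omega$ be the domain bounded by
\begin{equation}\label{curve}
\boxed{\gamma=\gamma_0+\Big(\sum_{j\ge j_*}F_j+\sum_{k\ge2^{j_*}}f_k\Big)n_0+\sum_{k\ge2^{j_*}}D_k .}
\end{equation}
A domain of the form \eqref{curve}, with arbitrary coefficients of modulus at most $2k$, is called \emph{admissible}. Uniformly over these domains, $\|\gamma-\gamma_0\|_{\mathcal C^1}\to0$ as $j_*\to\infty$.

\begin{theorem}\label{main}
Let $j_*$ be large enough. Almost surely, every sequence of real normalized Dirichlet eigenfunctions of $\Omega$ with eigenvalues tending to infinity satisfies {\rm(QUE)} and {\rm(QUEB)}.
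\end{theorem}

For admissible domains, $j\ge j_*$ and $|x-x'|\le d_j^{3/4}$, one has
\begin{equation}\label{osc}
\gamma'(x)-\gamma'(x')=\big(F_j'(x)-F_j'(x')\big)n_0(x')+O(\sigma_{j+1})=O(\sigma_j),
\end{equation}
with constants independent of $j_*$. Indeed, the terms $F_i$, $i<j$, and $f_k$, $k<2^{j-1}$, have total second derivative $O(d_j^{-1/2})$. The terms $F_i$, $i>j$, and $f_k$, $k\ge2^{j-1}$, have total slope $O(\sigma_{j+1})$. Finally $\sum D_k\in\mathcal C^{3/2}$. In particular $\gamma'$ is Dini continuous, so eigenfunctions belong to $\mathcal C^1(\overline\Omega)$.

\paragraph{Notation.} Given a small $h>0$, set
$$m=\lfloor\log_2\log_2(1/h)\rfloor,\qquad\eps=\sigma_m,\qquad s=\eps^\kappa,\qquad\theta=\eps^{0.9}.$$
We write $X\lesssim Y$ for $X\le CY$. We write $X\lo Y$, or $X=O_\lo(Y)$, if $|X|\le C_\iota\eps^{-\iota}Y$ for every $\iota>0$, and $X\approx Y$ if $X\lo Y\lo X$. Note that
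$$|\log h|\lo1,\qquad\eps^{-1}=h^{-o(1)},\qquad\sigma_{m+O(1)}\approx\eps .$$
By \eqref{osc}, the tangent varies by $O_\lo(\eps)$ on arcs of length $h^{1/100}$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(h^\infty)$. For a random estimate $X\lo Y$, this is required for each $\iota$.

\subsection{Grazing rays}

\begin{lemma}\label{graze}
Let $\Omega$ be admissible and $P\in\partial\Omega$. Let $\varphi$ be the polar angle at $P$, measured from the tangent.
\begin{enumerate}
\item If $Q\in\partial\Omega$ and $|\sin\varphi(Q)|\ge\theta$, then $|P-Q|\ge h^{o(1)}$.
\item Let $E$ be the set of such $Q$ for which $[P,Q]$ lies in $\overline\Omega$ and makes an angle at most $\theta$ with the tangent at $Q$. The integral of $\sin^2\varphi$ over the $h^{1/10}$-neighborhood of $\varphi(E)$ is $O_\lo(\theta^{5/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
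Consider the points with $\rho\le|P-Q|<2\rho$, and let $j_0$ be the least $j\ge j_*$ with $d_j\le\rho^2$. By \eqref{osc}, $|\sin\varphi(Q)|\lesssim\sigma_{j_0-3}$. Hence $j_0\le0.95m+O(1)$, which proves the first claim, and $|\sin\varphi(Q)|\lo\sigma_{j_0}$.

There are $O_\lo(1)$ dyadic values of $\rho$, so we fix one. Let $j_1$ be the least $j$ with $\sigma_{j+1}<\theta$. If $j_0\ge j_1$, the contribution is $O_\lo(\theta^3)$. Otherwise let $j_0\le j<j_1$, and let $I$ be a period of $F_j$ that meets $E$. On $I$, the direction of $[P,Q]$ is constant up to $O(d_j/\rho)=O(\sigma_{j+1})$. On $I$ and the adjacent periods,
$$\gamma'=\tau+F_j'n+O(\sigma_{j+1})$$
with fixed transversal vectors $\tau,n$. So on $E\cap I$, the slope $F_j'$ is within $O(\sigma_{j+1})$ of a fixed number.

Moreover $E\cap I\subset\operatorname{supp}F_j$. Otherwise $[P,Q]$ would be parallel to $\tau$ up to $O(\sigma_{j+1})$. It would then leave $\overline\Omega$ under the next bump, whose height is $2j\sigma_{j+1}d_j$, because $j_*$ is large.

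Since $\Theta'$ is a cubic polynomial with nondegenerate critical points on $[-1,1]$, the set $E\cap I$ is covered by $O(1)$ intervals of length $O(p_jd_j(\sigma_{j+1}/\sigma_j)^{1/2})$. Passing from level $j$ to level $j+1$ thus multiplies the total length of the periods meeting $E$ by at most $Cj(\sigma_{j+1}/\sigma_j)^{3/2}$. At level $j_1$ this length is $O_\lo(\rho(\theta/\sigma_{j_0})^{3/2})$. Each remaining period is seen from $P$ under an angle $O_\lo(\theta d_{j_1}/\rho)$, and $\theta d_{j_1}\gg h^{1/10}$. The integral is therefore $\lo\sigma_{j_0}^2\,\theta\,(\theta/\sigma_{j_0})^{3/2}\le\theta^{5/2}$.
\end{proof}

\subsection{Multiplier estimates}

\emph{From now until Section \ref{s52}, all domains are dilated by the factor $1/h$}, so that the relevant operator is $\Delta+1$. On $H_0^1(\Omega)$ we use the norm
$$\|u\|_*^2=\langle(|\Delta+1|+h)u,u\rangle ,$$
and we denote the dual norm by $\|\cdot\|_{*'}$. Let $\Omega^R$ be the set of points of $\Omega$ at distance less than $R$ from $\partial\Omega$.

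Let $x$ now denote arc length. Mollifying the inward normal at scale $h^{-0.98}$ gives a unit field $\n(x)$ that is within $O_\lo(\eps)$ of this normal and satisfies $|\n'|\lesssim h^{0.98}$. The map $(x,y)\mapsto\gamma(x)+y\n(x)$, $0<y<1/\eps$, defines \emph{collar coordinates}. In these coordinates the metric is Euclidean up to $O_\lo(\eps)$.

For $\psi(y)=(1+y/w)^{-r}$ and $u(0)=0$, an integration by parts gives the Hardy inequalities
\begin{equation}\label{hardy}
\int_0^Y\frac{\psi|u|^2}{(w+y)^2}\le\frac4{(r+1)^2}\int_0^Y\psi|u_y|^2,\qquad
\int_0^Y|\psi'||u||u_y|\le\frac{2r}{r+1}\int_0^Y\psi|u_y|^2 .
\end{equation}
It is essential that the last constant is smaller than $2$.

\begin{lemma}\label{mult}
Let $\Omega$ be admissible and $u\in H_0^1(\Omega)$.
\begin{enumerate}
\item For every disk $B_\rho$ of radius $\rho\ge1$, $\|u\|^2_{H^1(\Omega\cap B_\rho)}\lo\rho\|u\|_*^2$.
\item For $1\le R\le\eps^{-0.96}$, $\|u\|^2_{H^1(\Omega^R)}\lo R^3\|u\|_*^2$.
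\item If $u$ is an eigenfunction with eigenvalue $1+O(h)$, then $\|\partial_\nu u\|^2_{L^2(\partial\Omega)}+\|u\|^2_{H^1(\Omega^{10})}\lesssim h\|u\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $u$ be a real finite sum of eigenfunctions. Put $f=(\Delta+1)u$ and $\mathcal E=h\|u\|_{H^1}^2+\|f\|\|u\|_{H^1}$. For a Lipschitz field $X$ and a Lipschitz function $\varpi$,
\begin{align}
\int_{\partial\Omega}(X\cdot\nu)(\partial_\nu u)^2&=\int_\Omega 2DX\nabla u\cdot\nabla u-(\operatorname{div}X)(|\nabla u|^2-u^2)+2fX\cdot\nabla u,\label{rel}\\
0&=\int_\Omega\varpi(|\nabla u|^2-u^2)+u\nabla\varpi\cdot\nabla u+\varpi fu.\label{lag}
\end{align}
The choice $X(z)=X_0(hz)$, with $X_0$ smooth and transversal to $\partial\Omega_0$, gives $\|\partial_\nu u\|^2\lesssim\mathcal E$.

Next let $b=(\rho^2+|z-z_0|^2)^{1/2}$, $X=\nabla b$ and $\varpi=\Delta b$. Since $DX\ge\rho^2b^{-3}$ and $|\Delta^2b|\lesssim b^{-3}$, we get $\rho^2\int b^{-3}|\nabla u|^2\lesssim\mathcal E+\int b^{-3}u^2$. For large $\rho$, the last term is absorbed by using \eqref{lag} with $\varpi=b^{-3}$. Thus $\|u\|^2_{H^1(B_\rho)}\lesssim\rho\mathcal E$.

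Now let $1\le w\le Y\le\eps^{-0.98}$, $2\le r\lo1$ and $\beta=\eps/Y$. On $\{y<Y\}$ take $X=-\n\int_y^Y\psi$ and $\varpi=(1+\beta)(\psi-\psi(Y))$. Adding \eqref{rel} and \eqref{lag} gives
$$\int_{y<Y}\big(2\psi u_y+(1+\beta)\psi'u\big)\nabla y\cdot\nabla u+\beta\psi(|\nabla u|^2-u^2)\lesssim w\mathcal E+\psi(Y)\|u\|^2_{H^1(y<Y)},$$
up to a term $O(h^{1/2})\int\psi(|\nabla u|^2+u^2)$ coming from $\n'$. Here $\nabla y\cdot\nabla u=u_y+O_\lo(\eps)|\nabla u|$, and $\beta Y^2=\eps^2/\beta\le\eps^{0.02}$. By \eqref{hardy} and Young's inequality, the left side is at least $(r+1)^{-1}\int\psi u_y^2$. Take $r=\lceil20|\log h|\rceil$, $w=4Rr$ and $Y=10w$, so that $\psi(Y)\le h^{40}$. The inequalities of Poincar\'e and Caccioppoli give $\|u\|^2_{H^1(\Omega^R)}\lo R^3\mathcal E$.

For the third claim, take instead $r=10$, $w=20$ and $Y=\eps^{-1/2}$. The term containing $\psi(Y)$ is then controlled by the estimate just proved.

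Finally, split a general $u$ into spectral pieces. The piece with $|\Delta+1|>1$ has $H^1$ norm $\lesssim\|u\|_*$. The rest consists of $O(|\log h|)$ pieces on which $|\Delta+1|+h$ has a fixed dyadic size, and for each of them $\mathcal E\lesssim\|\cdot\|_*^2$.
\end{proof}

\section{The resolvent near the boundary}\label{s3}

\subsection{Reduction to a fixed domain}

Only two generations of random variables are used for a given $h$, namely $D_{k_1}$ and $f_{k_2}$, where $k_1=\lfloor\frac1{10}\log_2\frac1h\rfloor$ and $k_2=\lfloor\log_2\frac1h\rfloor+m$. We define $\n$ from the curve in which these two terms are omitted, and we set
$$a=\eps^{-0.92},\qquad w=\eps^{-0.95},\qquad\ell=2^{-m}\approx1 .$$

The term $D_{k_1}$ is made of \emph{patches} of length comparable to $h^{-0.9}$, with centers $x_p$ and profiles $\chi_p$. Up to the conditioning, the amplitude of a patch in the direction $-\n(x_p)$ is Gaussian, with standard deviation comparable to $h^{-0.8}$. We split off from it an independent Gaussian $t_p$ of standard deviation $a$, and we condition $t_p$ on $|t_p|\le a|\log h|$. The remaining components are conditioned so that the domain stays admissible. These modifications change the law of $\Omega$ by $O(h^\infty)$ in total variation.

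The term $f_{k_2}$ is made of bumps of width $\approx s$ and slope $\approx\eps|g_i|$. They are centered at \emph{sites} $x_i$, whose spacing is comparable to $\ell$.

\emph{We condition on all variables except $t=(t_p)$ and $g=(g_i)$.} All estimates are uniform in the conditioned variables. Let $\Omega_t$ be the domain with $g=0$, and $\Omega'$ the domain with $g=0$ and $t=0$.

\paragraph{The patches.} Let $r=\lceil20|\log h|\rceil$, and let $\psi$ be the multiple of $(1+y/w)^{-r}$ with $\int_{1/2}^{10w}\psi=1$. In the collar $\{y<10w\}$ of $\Omega'$, move the point $(x,y)$ by
$$-\Big(\int_{\max(y,1/2)}^{10w}\psi\Big)\sum_pt_p\chi_p(x)\n(x_p).$$
This identifies $\Omega'$ with $\Omega_t$. From now on $\|\cdot\|_*$ is the norm associated with $\Omega_t$. Put
$$t(x)=\sum_pt_p\chi_p(x),\qquad Z=1+t(x)\psi(y)\mathbf 1_{y>1/2},\qquad\varsigma=\gamma'\cdot\n,\qquad\mathbf j=(1-\varsigma^2)^{1/2}.$$
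Note that $|t(x)|\psi\lo\eps^{0.03}$ and $|\varsigma|\lo\eps$. Let $q_t$ be the bilinear form on $H_0^1(\Omega')$ given by $\int\nabla u\cdot\nabla v-uv$ outside the collar, and by
\begin{equation}\label{qt}
\iint\mathbf j^{-1}\big(Zu_xv_x+Z^{-1}u_yv_y-\varsigma(u_xv_y+u_yv_x)\big)-\mathbf jZuv\ dx\,dy
\end{equation}
inside it. On a patch, $\n$ varies by $O(h^{0.08})$ and $|\chi_p'|\lesssim h^{0.9}$. So the coefficients of $q_t$ differ from those of the Helmholtz form of $\Omega_t$ by $O(h^{0.07})$, and only in the collar. By Lemma \ref{mult}, the two forms differ by $O(h^{1/20})\|u\|_*\|v\|_*$. In the strip $\{y<1/2\}$, the form $q_t$ does not depend on $t$.

\paragraph{The sites.} Choose disjoint cells $C_i=\{|x-x_i|<c_0\ell,\ 0<y<c_0\ell\}$, and let $C_i'$ be the cell of half the size. Let $P_iu$ solve the equation of $q_t$ in $C_i$ with the boundary values of $u$. Let $u^\flat$ solve the flat equation $(\partial_x^2+\partial_y^2+1)u^\flat=0$ in $C_i'$ with the boundary values of $P_iu$. Define
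$$|u|_i=\|P_iu\|_{H^1(C_i')},\qquad e_i(u)=\partial_yu^\flat(x_i,0).$$
These objects do not depend on $t$. One has $|e_i(u)|\lo|u|_i$ and $\|P_iu-u^\flat\|_{H^1(C_i')}\lo\eps|u|_i$.

Let $G^\flat$ be the outgoing Dirichlet Green function of $-\partial_x^2-\partial_y^2-1$ on the half-plane $\{y>0\}$. Its imaginary part is a smooth solution of the flat equation in each variable. The method of images thus gives, for $|x_i-x_k|\le2$,
\begin{equation}\label{J}
\Im G^\flat(e_i,e_k)=\mathcal J(x_i-x_k)+O_\lo(\eps),\qquad\mathcal J(x)=\frac{J_1(x)}{2x},\qquad\mathcal J(0)=\frac14,
\end{equation}
where $J_1$ is the Bessel function.

\begin{lemma}\label{red}
There are numbers $c_i\approx\eps s^2$, a real symmetric form $V_0$ independent of $g$, and centered real symmetric forms $R_i=R_i(g_i)$, all independent of $t$, such that
$$|V_0(u,v)|\lo\eps^2s^2\sum_i|u|_i|v|_i,\qquad|R_i(u,v)|\lo\eps s^3|u|_i|v|_i,$$
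and such that the following holds with $W=\sum_ic_ig_i\,e_i\otimes e_i$. Let $\phi$ be an eigenfunction of $\Omega$ with eigenvalue $1+O(h^2)$ and $h\|\phi\|^2=1$, and let $\tilde\phi$ be its pullback to $\Omega'$. There is $u\in H_0^1(\Omega')$ with $\|u-\tilde\phi\|_{H^1}\lo\eps$ and
\begin{equation}\label{quasi}
\Big\|\Big(q_t+V_0+W+\sum_iR_i\Big)u\Big\|_{*'}\lesssim h^{1/20}.
\end{equation}
\end{lemma}

\begin{proof}
The bump at $x_i$ is produced by a displacement $g_i\mathbf b_i$. The field $\mathbf b_i$ has Lipschitz constant $O_\lo(\eps)$ and is supported in a box $B_i\subset C_i'$ of side $\approx s$. Pulling back by this displacement adds to $q_t$ a form
\begin{multline*}
N_i(u,v)=g_i\int(\operatorname{div}\mathbf b_i)(\nabla u\cdot\nabla v-uv)-(D\mathbf b_i+D\mathbf b_i^T)\nabla u\cdot\nabla v\\+O_\lo(\eps^2)\|u\|_{H^1(B_i)}\|v\|_{H^1(B_i)} .
\end{multline*}
For $u=v=y$, the divergence theorem shows that the integral is $c_i+O_\lo(\eps s^3)$, where $c_i=\int_{\partial\Omega'}\mathbf b_i\cdot\n\approx\eps s^2$. Taylor's formula for $u^\flat$ gives
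$$\|P_iu-e_i(u)y\|_{H^1(B_i)}\lo s^2|u|_i,\qquad\|P_iu\|_{H^1(B_i)}\lo s|u|_i .$$
Define $P_i^g$ like $P_i$, with $q_t+N_i$ in place of $q_t$. Then $\|P_i^gu-P_iu\|_{H^1}\lo\eps s|u|_i$. With all integrals restricted to $C_i$, it follows that
\begin{align*}
T_i(u,v)&:=(q_t+N_i)(P_i^gu,P_i^gv)-q_t(P_iu,P_iv)\\&=N_i(P_i^gu,P_iv)=c_ig_ie_i(u)e_i(v)+O_\lo(\eps s^3)|u|_i|v|_i .
\end{align*}
Moreover $T_i$ is linear in $g_i$ up to $O_\lo(\eps^2s^2)|u|_i|v|_i$. Set $V_0=\sum\E T_i$ and $R_i=T_i-\E T_i-c_ig_ie_i\otimes e_i$.

Let $u$ be obtained from $\tilde\phi$ by substituting $P_i\tilde\phi$ in each cell. Let $v^g$ be obtained from $v$ by substituting $P_i^gv$. Then
$$\Big(q_t+\sum T_i\Big)(u,v)=\Big(q_t+\sum N_i\Big)(\tilde\phi,v^g).$$
The right side vanishes except for the errors $O(h^{0.07})$ in the collar and $O(h^2)$ in the eigenvalue. Lemma \ref{mult} gives \eqref{quasi}. The same errors control $\tilde\phi-P_i^g\tilde\phi$, whence the bound on $u-\tilde\phi$.
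\end{proof}

\subsection{Absence of refocusing}

Let $H$ be the self-adjoint operator on $L^2(\Omega')$ defined by $q_t+V_0$. Let $(v_{ik})$ be a complex symmetric matrix with $|v_{ik}|\le\eps^2$, with $v_{ik}=0$ for $|x_i-x_k|>2$, and with negative semidefinite imaginary part. For $\eta>0$, put
$$A_t=H+\sum_{i,k}v_{ik}\,e_i\otimes e_k-\ii\eta h,\qquad G=A_t^{-1},\qquad G(f,f')=f'(Gf).$$
The form $G(\cdot,\cdot)$ is symmetric. If $u=Gf$, taking imaginary parts gives $\eta h\|u\|^2\le|f(\bar u)|$. Testing the equation with $\operatorname{sign}(-\Delta_{\Omega_t}-1)\bar u$ and using Lemma \ref{mult}, we obtain
\begin{equation}\label{apriori}
\|Gf\|_*^2\lesssim\|f\|_{*'}^2+\eta^{-1}|f(\overline{Gf})|,\qquad\|Gf\|_*\lesssim(1+\eta^{-1})\|f\|_{*'} .
\end{equation}

\begin{proposition}\label{local}
Let $\eps^2s^5\le\eta\le1$. Let $e,e'$ be real functionals of norm $O_\lo(1)$ on $H^1(C_i)$ and $H^1(C_k)$. Assume that $e$, $e'$ and $(v_{ik})$ do not depend on $t$. Then, w.o.p.,
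\begin{align*}
|G(e,e')|&\lo(1+|x_i-x_k|)^{-1/2}+s^{100}+\eta^{1/2},\\
|G(e,e')-G^\flat(e,e')|&\lo s^{100}+\eta^{1/2}\qquad\text{if }|x_i-x_k|\le2 .
\end{align*}
\end{proposition}

\subsection{Proof of Proposition \ref{local}}\label{s33}

\paragraph{Step 1: complex displacements.} Let one variable $t_p$ range over the rectangle
\begin{equation}\label{rect}
|\Re t_p|\le a|\log h|,\qquad0\le\Im t_p\le a,
\end{equation}
the others being real. We claim that $A_t:H_0^1\to H^{-1}$ is invertible, with inverse of norm $O(h^{-2})$. The inverse is then holomorphic in $t_p$.

Put $\tau(x)=\Im t(x)\ge0$, $\vartheta=\arg(1+t(x)\psi(y))$ and $\beta=\eps/w$. We test with $\mathsf n\bar u$, where
$$\mathsf n=\exp\big(-\ii(1+\beta)(\vartheta(x,y)-\vartheta(x,10w))\big)$$
in the collar and $\mathsf n=1$ outside. One has $\vartheta=\tau\psi(1+O_\lo(\eps^{0.03}))$ and $\vartheta_y=\tau\psi'(1+O_\lo(\eps^{0.03}))$. Since $|\chi'|\lesssim\chi^{0.99}$, one also has $|\tau'|\le h^{1/2}\tau+h^{19}$. In what follows we omit terms $O(h^{10})\|u\|_{H^1}^2$.

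For $y>1/2$, the arguments of $Z\mathsf n$ and $Z^{-1}\mathsf n$ are $-\beta\vartheta$ and $-(2+\beta)\vartheta$. By \eqref{qt}, the density of $-\Im q_t(u,\mathsf n\bar u)$ is therefore at least $\tau$ times
\begin{multline*}
(2-\iota)\psi|u_y|^2+\tfrac\beta2\psi|u_x|^2-2\beta\psi|u|^2\\-(1+\iota)|\psi'||u||u_y|-O_\lo(\eps)(\psi|u_y|+|\psi'||u|)|u_x|-O(h^{1/2})\psi|u||\nabla u|,
\end{multline*}
where $\iota\lo\eps^{0.03}$. For $y<1/2$, the first three terms are replaced by $\psi((1-\iota)|\nabla u|^2-(1+\iota)|u|^2)$.

Fix $x$, and let $X_1^2=\int_0^{1/2}\psi|\nabla u|^2$ and $X_2^2=\int_{1/2}^{10w}\psi|u_y|^2$. By Poincar\'e's inequality, the replaced terms contribute at least $X_1^2/2$. Write $u=u_1+u_2$ with $u_1(y)=u(\min(y,1/2))$. Applying \eqref{hardy} to $u_2$, and using $|u_1|\lesssim\psi(0)^{-1/2}X_1$, we get
$$\int|\psi'||u||u_y|\le\frac{2r}{r+1}X_2^2+C(r/w)^{1/2}X_1(X_1+X_2).$$
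The other negative terms are absorbed by Young's inequality and \eqref{hardy}, because $\beta w^2=\eps^2/\beta=\eps^{0.05}$. Hence
$$-\Im q_t(u,\mathsf n\bar u)\ge c\int_{y<1/2}\tau\psi(|\nabla u|^2+|u|^2).$$

The form $V_0+\sum v_{ik}e_i\otimes e_k$ has nonpositive imaginary part at $(u,\bar u)$. Its value at $(u,(\mathsf n-1)\bar u)$ is $O_\lo(\eps^2)$ times the last integral. Thus
$$-\Im A_t(u,\mathsf n\bar u)\ge\tfrac12\eta h\|u\|^2-O(h^{10})\|u\|_{H^1}^2 .$$
Also $\Re A_t(u,\bar u)\ge\frac12\|\nabla u\|^2-2\|u\|^2$. These two inequalities and the Fredholm alternative prove the claim.

\paragraph{Step 2: the wave near the source.} Let $t$ be real, let $P$ be the point of $\partial\Omega_t$ with parameter $x_i$, and let $r_1=h^{-0.9}$. Use Cartesian coordinates $(X,Y)$ and polar coordinates $(\rho,\varphi)$ at $P$, with the $X$-axis tangent. For $\rho\le3r_1$, the boundary is a graph $Y=F(X)$ with $|F'|\lo\eps$. In this step $(x,y)$ are the collar coordinates of $\Omega_t$ centered at $P$; they agree with the previous ones in the cells. Let $\chi_0$ be a smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

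Let $f$ have norm $1$ in $H^{-1}$ and be supported in $\{\rho\le R\}$, and let $4\le4R\le R_0\le\eps^{-1/2}$. Extend $v=G^\flat f$ as an odd function of its second variable. By the asymptotics of the Hankel function, for $\rho\ge R_0/2$,
$$v=e^{\ii\rho}A,\qquad|\partial^\alpha A|\lesssim R^C\rho^{-1/2-|\alpha|}\quad(|\alpha|\le2).$$
The following function vanishes on the boundary:
$$\tilde v=\chi_0(\rho/R_0)\,v(x,y)+(1-\chi_0(\rho/R_0))\Big(v(X,Y)-\chi_0(R_0^{1/2}Y/\rho)\,e^{\ii\rho}A(X,F(X))\Big).$$
We call its last term the corrector. The two systems of coordinates differ by a map with differential $I+O_\lo(\eps)$. So in $\{\rho\le3R_0\}$, the error $(-\Delta-1)\tilde v-f$ has norm $O_\lo(\eps R_0^C)$ in $H^{-1}$.

For $\rho\ge2R_0$, the error comes from the corrector only. Since $A$ is odd, $A(X,F(X))$ is $O_\lo(\eps R^C\rho^{-1/2})$ and its derivative is $O_\lo(\eps R^C\rho^{-3/2})$. We use
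$$(\Delta+1)(e^{\ii\rho}b)=e^{\ii\rho}(2\ii\partial_\rho b+\ii b/\rho+\Delta b),$$
and integrate once by parts the term with two derivatives of $A(X,F(X))$. Tested against $u$, the error is then
$$\lo\eps R^C\int\rho^{-3/2}(|u|+|\nabla u|),$$
where the integral is over sectors of opening $O(R_0^{-1/2})$. By Lemma \ref{mult}(1) on dyadic annuli, this is $O_\lo(\eps R^CR_0^{-1/4})\|u\|_*$.

Apply this construction to $f=e$, with $R=1$ and $R_0=\eps^{-4c_1}$. Apply it once more to the error in $\{\rho\le3R_0\}$, with radii $4R_0$ and $16R_0$, and subtract. If the absolute constant $c_1\le1/8$ is small enough, we obtain a function, still denoted by $\tilde v$, with the following properties in $\{\rho\le3r_1\}$.
\begin{itemize}
\item It solves $(-\Delta-1)\tilde v=e$ up to an error $O_\lo(\eps^{1+c_1})$ in $\|\cdot\|_{*'}$.
\item It equals $G^\flat e+O(\eps^{1/2})$ in $H^1(\rho\le4)$. Its $H^1$ norm on a unit disk at distance $\rho$ is $O_\lo((1+\rho)^{-1/2})$.
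\item For $\rho\ge\eps^{-1}$, it equals, up to the correctors, a free wave $v=e^{\ii\rho}A$ with $A$ odd and $|\partial^\alpha A|\lo\rho^{-1/2-|\alpha|}$. In particular $|v|+|\partial_\rho v|\lo|\sin\varphi|\,\rho^{-1/2}$.
\end{itemize}
The constant $c_1$ does not depend on $\kappa$. We fix $\kappa=c_1/200$.

\paragraph{Step 3: the first reflection.} Condition on the $t_p$ whose patches come within $10r_1$ of the source. Call the other variables \emph{far}. Let $(\omega_b)$ be a smooth partition of unity in $\varphi$ at scale $h^{1/5}$, and let $\Sigma_b$ be the closed cone over the tripled support of $\omega_b$.

Consider the domain in which the far variables vanish. If $\sin\varphi\ge\theta$ on $\Sigma_b$, let $Q_b\ne P$ be a boundary point in $\Sigma_b$ nearest to $P$, and let $x_b$ be its parameter. Call $b$ \emph{good} if moreover $[P,Q_b]$ makes an angle larger than $\theta$ with the tangent at $Q_b$. Let $\omega$ be the sum of the good $\omega_b$. By Lemma \ref{graze},
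\begin{equation}\label{badrays}
|P-Q_b|\ge h^{-1+o(1)},\qquad\int_{\sin\varphi\ge-\theta}(1-\omega)^2\sin^2\varphi\,d\varphi\lo\theta^{5/2}.
\end{equation}

Let $b$ be good. Within distance $r_1$ of $Q_b$, the tangent varies by $O_\lo(\eps)\ll\theta$. So for every value of the far variables, $\partial\Omega_t$ crosses $\Sigma_b$ as a graph within distance $h^{-0.8-o(1)}$ of $Q_b$. Let $v_b$ be $\omega_bv$ in front of this crossing, and zero behind it. Let $\zeta(y)$ be smooth, equal to $0$ for $y<1/8$ and to $1$ away from $\{y<1/4\}$. Define $U\in H_0^1(\Omega_t)$ by
$$U=\chi_0(\rho/r_1)\,\tilde v+(1-\chi_0(\rho/r_1))\,\zeta\sum_{b\text{ good}}v_b .$$
Besides the error of Step 2, $A_tU-e$ contains the following terms. We estimate them in $\|\cdot\|_{*'}$ by Lemma \ref{mult}.
\begin{itemize}
\item The commutator $[\Delta,\chi_0(\rho/r_1)]$ acts on $(1-\omega)v$ and on the correctors. By \eqref{badrays} and Step 2, it gives $O_\lo(\theta^{5/4}+\eps^{1+c_1})=O_\lo(\eps^{1+c_1})$.
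\item One has $|[\Delta,\omega]v|\lo h^{-2/5}\rho^{-5/2}$ for $\rho\ge r_1$, which gives $O_\lo(h^{1/2})$.
\item The difference between $A_t$ and the Helmholtz form gives $O_\lo(\eps^2+\eta)$. Indeed $h\|U\|^2+\sum_k|U|_k^2\lo1$, and the $H^1$ norm of $U$ in the collar is $h^{-o(1)}$.
\item The cutoff $\zeta$ gives the functionals $u\mapsto\int\nabla\zeta\cdot(v_b\nabla u-u\nabla v_b)$, with integration near $Q_b$.
\end{itemize}

Let $f_b$ be the last functional when the far variables vanish. For other values, its domain of integration is displaced by $-t(x_b)\n(x_b)+O(h^{0.07})$. This multiplies $e^{\ii\rho}$ by $e^{\ii k_bt(x_b)}(1+O(h^{0.07}))$, where
$$k_b=-\n(x_b)\cdot\frac{Q_b-P}{|Q_b-P|}\ge\frac\theta2 .$$
The amplitudes vary slowly and have size at most $h^{1/2-o(1)}$. The supports have bounded overlap and total area $O(1/h)$. Therefore
\begin{equation}\label{param}
A_tU=e+f^{\rm good}+f^{\rm bad},\qquad f^{\rm good}=\sum_{b\text{ good}}e^{\ii k_bt(x_b)}f_b,\qquad\|f^{\rm bad}\|_{*'}\lo\eps^{1+c_1}+\eta .
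\end{equation}

\paragraph{Step 4: cancellation between patches.} Assign each good $b$ to a far patch $p$ with $\chi_p(x_b)\ge\chi(1/2)$. This decomposes $S=G(f^{\rm good},e')$ as $\sum_pS_p$. For all real $t$, Lemma \ref{mult} and \eqref{apriori} give
\begin{equation}\label{Sp}
|S_p|\le h^{1/20-o(1)},\qquad|S|+\sum_p|\partial_{t_p}S|\le h^{-o(1)} .
\end{equation}
The first bound holds because the supports assigned to $p$ have area $O(h^{-0.9})$. For the second, we use $\partial_{t_p}G=-G(\partial_{t_p}q_t)G$. The forms $\partial_{t_p}q_t$ have bounded coefficients, supported in the collar with bounded overlap.

The mean of $S_p$ with respect to $t_p$ is $O(h^\infty)$. Indeed, by Step 1 we may move the Gaussian integral to the other three sides of the rectangle \eqref{rect}. On the vertical sides the Gaussian density is $O(h^\infty)$. On the top side, $|e^{\ii k_bt(x_b)}|\le e^{-c\theta a}=O(h^\infty)$.

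We now integrate by parts, as in Stein's method. Let $\pi$ be the density of $t_p$, and let $\Phi$ be bounded with mean zero. Then $\Phi^\sharp(t)=\pi(t)^{-1}\int_t^\infty\Phi\pi$ satisfies $|\Phi^\sharp|\lesssim a\|\Phi\|_\infty$ and $\E[\Phi\Psi]=\E[\Phi^\sharp\Psi']$. Applying this to each $S_p$ and using \eqref{Sp}, we get for every integer $n\ge1$
$$\E|S|^{2n}=\sum_p\E\big[S_p\bar S|S|^{2n-2}\big]\le C_nh^{1/20-o(1)}\,\E|S|^{2n-2}+O(h^\infty).$$
Hence $|S|\le h^{1/50}$ w.o.p.

\paragraph{Conclusion.} By \eqref{param}, $G(e,e')=e'(U)-S-f^{\rm bad}(Ge')$. Since $\eps^{1+c_1}\eta^{-1/2}\le s^{100}$, the first inequality of \eqref{apriori} gives
$$|G(e,e')-e'(U)|\lo(s^{100}+\eta^{1/2})\big(1+|G(e',e')|\big)^{1/2}.$$
Used first with $e'$ in place of $e$, this shows that $|G(e',e')|\lo1$. The proposition now follows from the properties of $\tilde v$. \qed

\section{Isotropy of the Neumann traces}\label{s4}

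\subsection{Statement and first estimates}

By \eqref{J}, $\mathcal J$ is the correlation function of the Neumann trace of an isotropic wave. The next result says that every eigenfunction has these correlations.

\begin{proposition}\label{iso}
Let $(b_{ik})$ be a real matrix independent of $t$ and $g$. Assume that $|b_{ik}|\lo1$, that $b_{ik}=0$ for $|x_i-x_k|>2$, and that
\begin{equation}\label{zero}
\sum_kb_{ik}\mathcal J(x_i-x_k)=0\quad\text{for all }i .
\end{equation}
Let $B(u)=\Re\sum b_{ik}e_k(u)\overline{e_i(u)}$. Then, w.o.p., all the functions $u$ of Lemma \ref{red} satisfy $|B(u)|\lo s^{1/64}$.
\end{proposition}

Let $\eta_0=\eps^2s^4\approx c_i^2$, which is the rate of scattering by the sites. Define $K>0$ by
$$K^2=(H+2)^{-1}+\sum_{\eta\in\{\eta_0,2\eta_0,4\eta_0,\dots\},\ \eta\le1/h}\Im(H-\ii\eta h)^{-1}.$$
It is comparable to $(|H|+\eta_0h)^{-1}$. Put $\|u\|_K=\|K^{-1}u\|$ and $\Gamma_{ik}=\langle Ke_i,Ke_k\rangle$.

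\begin{lemma}\label{Kest}
With overwhelming probability in $t$,
$$\sum_i|u|_i^2\lo\|u\|_*^2\lo\eta_0^{-1}\|u\|_K^2,\qquad\max_i|u|_i\lo\|u\|_K,\qquad\max_i\sum_k\Gamma_{ik}^4\lo s^{200}/\eta_0 .$$
\end{lemma}

\begin{proof}
By \eqref{apriori}, $\|Kf\|^2\lo\eta_0^{-1}\|f\|_{*'}^2$. The first claim follows by duality and Lemma \ref{mult}.

The map $P_i:H^1(C_i)\to H^1(C_i')$ has singular values $\alpha_n\lo1/n$. To see this, use Caccioppoli's inequality twice on nested rectangles, and recall that the singular values of $H^1\hookrightarrow L^2$ decay like $n^{-1/2}$. Thus $|u|_i^2=\sum\alpha_n^2|e^{(n)}(u)|^2$, with real unit functionals $e^{(n)}$ independent of $t$. For $n\le1/h$, Proposition \ref{local} and \eqref{apriori} give $\|Ke^{(n)}\|\lo1$. For larger $n$, the bound $\|Ke^{(n)}\|^2\lo\eta_0^{-1}$ suffices. This proves the second claim.

Write $\Gamma=\Gamma'+\Gamma''$, where $\Gamma''$ collects the terms with $\eta<\eps^{1/5}$. By \eqref{apriori}, $\|\Gamma'\|^4\lo\eps^{-4/5}$. By Proposition \ref{local}, $|\Gamma''_{ik}|\lo(1+|x_i-x_k|)^{-1/2}+s^{100}$. By positivity, $\sum_k(\Gamma_{ik}'')^2\le\|\Gamma''\|\Gamma''_{ii}\lo1/\eta_0$. The third claim follows.
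\end{proof}

We use the matrix Bernstein inequality \cite{Tropp}. If $Y_i$ are independent centered self-adjoint $d\times d$ matrices with $\|Y_i\|\le R$ and $\|\sum\E Y_i^2\|\le\sigma^2$, then
$$\mathbb P\Big(\Big\|\sum Y_i\Big\|\ge x\Big)\le2d\exp\Big(-\frac{x^2}{2\sigma^2+2Rx/3}\Big).$$
For $Y_i=KR_iK$, Lemma \ref{Kest} gives $R\lo\eps s^3$ and $\sigma^2\lo\eps^2s^6/\eta_0=s^2$. Truncating the singular value expansions at $n\le1/h$ makes $d$ polynomial in $1/h$, at a negligible cost. The same argument applies to $W$. So, w.o.p.,
$$\Big\|K\sum R_iK\Big\|\lo s,\qquad\|KWK\|\lo1 .$$

Let $K_\iota$ be defined like $K$, with $\eta_0\eps^{-\iota}$ in place of $\eta_0$, for a small fixed $\iota>0$. The same proof gives $\|K_\iota(W+\sum R_i)K_\iota\|=o(1)$. Testing \eqref{quasi} with $\operatorname{sign}(H)\bar u$ then yields $\|u\|_{K_\iota}^2\lesssim\eta_0\eps^{-\iota}$. Since $\iota$ is arbitrary, the functions $u$ of Lemma \ref{red} satisfy, w.o.p.,
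\begin{equation}\label{uK}
\|u\|_K^2\lo\eta_0,\qquad\|K(H+W)u\|^2\lo s^2\eta_0 .
\end{equation}

\subsection{The free model}

Let $\mathcal F$ be the full Fock space with one creation operator $l_i$ for each site. Thus $l_i^*l_k=\delta_{ik}$ and $\sum l_il_i^*\le1$. The operators $l_i+l_i^*$ form a free semicircular family. Set
$$W_{\rm free}=\sum_ic_i\,(e_i\otimes e_i)\otimes(l_i+l_i^*).$$
It acts on $\mathcal F$-valued functions $\Psi$. We write $\Psi_i=e_i(\Psi)\in\mathcal F$ and $B(\Psi)=\Re\sum b_{ik}\langle\Psi_k,\Psi_i\rangle$.

\begin{lemma}\label{free}
With overwhelming probability in $t$, the following holds. If $\|\Psi\|_K=1$ and $\|K(H+W_{\rm free})\Psi\|\le s^{1/2}$, then $\eta_0|B(\Psi)|\lo s^{1/32}$.
\end{lemma}

\begin{proof}
\emph{Step 1: a damped resolvent.} Put $m_i=\Re G^\flat(e_i,e_i)+\ii/4$ and $\eta=\eta_0s^{1/4}$, and let
$$G=\Big(H-\sum_jc_j^2m_j\,e_j\otimes e_j-\ii\eta h\Big)^{-1},\qquad M_{ik}=G(e_i,e_k)=M_{ki}.$$
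By Proposition \ref{local} and \eqref{J},
\begin{equation}\label{Mloc}
|M_{ii}-m_i|\lo s,\qquad|\Im M_{ik}-\mathcal J(x_i-x_k)|\lo s\quad(|x_i-x_k|\le2).
\end{equation}
The resolvent identity for $G-G^*$ reads
\begin{equation}\label{ward}
\Im M_{ik}=\frac14\sum_jc_j^2M_{ij}\overline{M_{kj}}+D_{ik},\qquad D_{ik}=\eta h\langle Ge_i,Ge_k\rangle .
\end{equation}
In particular $\eta_0\sum_j|M_{ij}|^2\lo1$, $\|M\|\lo1/\eta_0$ and $\eta h\|Ge_i\|^2\lo1$. The equation of $Ge_i$ and Lemma \ref{Kest} then give
$$\|Ge_i\|_K\lesssim\|KHGe_i\|+(\eta_0h)^{1/2}\|Ge_i\|\lo s^{-1/8}.$$

Let $\mathsf b$ be the symmetric part of $(b_{ik})$, and $\tau=\eta_0s^{1/2}$. Adding $\tau\sum\mathsf b_{ik}e_i\otimes e_k$ to $G^{-1}$ produces a matrix $M'$ that also satisfies \eqref{Mloc} and $\|M'\|\lo1/\eta_0$. Moreover $M'=M-\tau M\mathsf bM+\tau^2M\mathsf bM'\mathsf bM$. Comparing diagonal entries gives $\tau|(M\mathsf bM)_{jj}|\lo s+\tau^2/\eta_0^2$, that is,
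\begin{equation}\label{cross}
\eta_0|(M\mathsf bM)_{jj}|\lo s^{1/2}.
\end{equation}

\emph{Step 2: outgoing and incoming amplitudes.} Write $c_j\Psi_j=\xi_j^++\xi_j^-$, where
$$\xi_j^-=-2\ii(l_j^*+c_jm_j)\Psi_j,\qquad\xi_j^+=2\ii(l_j^*+c_j\bar m_j)\Psi_j .$$
By Lemma \ref{Kest}, $\sum c_j^2\|\Psi_j\|^2\lo1$ and $\sum\|l_j^*\Psi_j\|^2\le\max\|Ke_j\|^2\lo1$. So $\|\xi^\pm\|\lo1$ in $\ell^2(\mathcal F)$. With $F=(H+W_{\rm free})\Psi$, one has
$$G^{-1}\Psi=F-\ii\eta h\Psi-\sum_jc_j\,e_j\otimes\big(l_j\Psi_j+\tfrac\ii2\xi_j^-\big).$$
Apply $G$, then $e_i$, then $l_i^*$. With $(\mathcal R\xi)_i=-l_i^*\sum_jM_{ij}c_j\xi_j$, the result is
$$\tfrac\ii2(\xi^--\mathcal R\xi^-)_i=c_i(m_i-M_{ii})\Psi_i+l_i^*G(e_i,F-\ii\eta h\Psi).$$
Since $\sum l_il_i^*\le1$ and $\eta_0h\|\Psi\|^2\lesssim1$, the norm of the right side in $\ell^2(\mathcal F)$ is
$$\lo s+\max_i\|Ge_i\|_K\|KF\|+\eta h\max_i\|Ge_i\|\|\Psi\|\lo s^{1/8}.$$

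The adjoint is $(\mathcal R^*\xi)_j=-c_j\sum_i\overline{M_{ij}}\,l_i\xi_i$. The $l_i$ are isometries with orthogonal ranges, so \eqref{Mloc} and \eqref{ward} give $\|\mathcal R^*\|^2\le1+O_\lo(s)$. Expanding the square, we find $\|\xi^--\mathcal R^*\xi^-\|^2\lo s^{1/8}$. The same argument with $G^*$ applies to $\xi^+$. Hence, with errors $O_\lo(s^{1/16})$ in $\ell^2(\mathcal F)$,
\begin{equation}\label{fix}
\xi_j^+\simeq-c_j\sum_iM_{ij}\,l_i\xi_i^+,\qquad\xi_j^-\simeq-c_j\sum_i\overline{M_{ij}}\,l_i\xi_i^- .
\end{equation}

Insert \eqref{fix} into $B(\Psi)$. The terms containing $\langle\xi_j^+,\xi_j^-\rangle$ are controlled by \eqref{cross}. With $\rho_j^\pm=\|\xi_j^\pm\|^2/c_j^2$, we are left with
\begin{equation}\label{Bsum}
\eta_0B(\Psi)=\sum_\pm\eta_0\Re\sum_{i,k}b_{ik}\sum_jc_j^2\rho_j^\pm M_{ij}\overline{M_{kj}}+O_\lo(s^{1/16}).
\end{equation}

\emph{Step 3: entropy.} Let $\rho=\rho^\pm$, so that $\eta_0\sum\rho_j\lo1$. The matrix $Q_{ij}=c_i^2c_j^2|M_{ij}|^2$ is symmetric. Taking norms in \eqref{fix}, and using \eqref{ward}, we obtain
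$$\sum_j\Big|c_j^2\rho_j-\sum_iQ_{ij}\rho_i\Big|\lo s^{1/16},\qquad\sum_jQ_{ij}=c_i^2\big(1-4D_{ii}+O_\lo(s)\big).$$
Summing the first relation without absolute values gives $\eta_0\sum\rho_iD_{ii}\lo s^{1/16}$. It follows that $\sum_j|\sum_iQ_{ij}(\rho_j-\rho_i)|\lo s^{1/16}$. Multiply the $j$-th inner sum by $\log\tilde\rho_j=O_\lo(1)$, where $\tilde\rho=\rho+h^2$, and symmetrize. Since $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$, we get
$$\sum_{i,j}Q_{ij}\big(\tilde\rho_i^{1/2}-\tilde\rho_j^{1/2}\big)^2\lo s^{1/16}.$$
Also $\eta_0\sum_{i,j,k}|b_{ik}|c_j^2|M_{kj}|^2(\tilde\rho_i+\tilde\rho_j)\lo1$. By the Cauchy--Schwarz inequality, replacing $\rho_j$ by $\rho_i$ in \eqref{Bsum} therefore costs $O_\lo(s^{1/32})$. By \eqref{ward}, the resulting expression is
$$4\eta_0\Re\sum_i\rho_i\sum_kb_{ik}(\Im M_{ik}-D_{ik}).$$
The part with $\Im M_{ik}$ is $O_\lo(s)$, by \eqref{zero} and \eqref{Mloc}. The other part is $O_\lo(s^{1/32})$, because $|D_{ik}|\lo D_{ii}^{1/2}$.
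\end{proof}

\subsection{Proof of Proposition \ref{iso}}

We use \cite[Theorem 2.1]{BBH}. Let $\mathsf X=\mathsf A_0+\sum g_i\mathsf A_i$, with self-adjoint $d\times d$ matrices $\mathsf A_i$ and independent standard Gaussians $g_i$. Let $\mathsf X_{\rm free}$ be obtained by replacing the $g_i$ with a free semicircular family. Let $\sigma^2=\|\sum_{i\ge1}\mathsf A_i^2\|$, and let $v^2$ be the norm of the matrix $(\operatorname{Tr}\mathsf A_i\mathsf A_k)_{i,k\ge1}$. Then, with probability at least $1-e^{-x^2}$,
\begin{equation}\label{bbh}
\operatorname{sp}\mathsf X\subset\operatorname{sp}\mathsf X_{\rm free}+C\big((v\sigma)^{1/2}(\log d)^{3/4}+vx\big)[-1,1].
\end{equation}
We also use the elementary bound $\|\mathsf X_{\rm free}-\mathsf A_0\|\le2\sigma$.

Fix $t$ as in Lemmas \ref{Kest} and \ref{free}. Up to probability $O(h^\infty)$, we may treat the $g_i$ as unconditioned Gaussians. Let
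$$X=K(H+W)K=KHK+\sum g_i\mathsf A_i,\qquad\mathsf A_i=c_i\,Ke_i\otimes Ke_i,$$
and let $\mathbb B$ be the operator of the form $\pm\eta_0B(K\,\cdot)$. Lemma \ref{Kest} gives $\sigma+\|X_{\rm free}\|+\|\mathbb B\|\lo1$. Put $\alpha_0=s^{1/64}$ and $\beta=s^{-3/2}$. Lemma \ref{free} implies that
$$\mathbb B-\beta X_{\rm free}^2\le\alpha_0/2 .$$
Consider, for $\alpha\in[\alpha_0,1/h]$,
$$\mathbb X(\alpha)=\begin{pmatrix}\mathbb B-\alpha&\beta^{1/2}X\\ \beta^{1/2}X&1\end{pmatrix}.$$
By the Schur complement formula, $\mathbb X_{\rm free}(\alpha)$ has no spectrum in $[-s^2,s^2]$. Two reductions allow us to transfer this gap to $\mathbb X(\alpha)$.

First, round the spectrum of the bounded operator $KHK$ to multiples of $h$. The images of the vectors $Ke_i$ under the resulting spectral projections span a reducing subspace of dimension $O(h^{-3})$. On its complement there is no randomness.

Second, we remove a few Gaussian directions to make $v$ small. Let $\mathcal Q_{ik}=\operatorname{Tr}\mathsf A_i\mathsf A_k=c_ic_k\Gamma_{ik}^2$, and let $\Pi$ be the spectral projection of $\mathcal Q$ on $(s^{50},\infty)$. By Lemma \ref{Kest},
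$$\operatorname{Var}(\Pi g)_i=\Pi_{ii}\le s^{-100}(\mathcal Q^2)_{ii}\lo\eta_0s^{100}.$$
Hence
$$\Big\|\sum(\Pi g)_i\mathsf A_i\Big\|\le\max_i|(\Pi g)_i|\,\Big\|\sum\mathsf A_i\Big\|\lo s^{50},$$
both w.o.p. and in mean square. The mean square bound controls the parameter $\sigma$ of this part, and hence the norm of its free counterpart. Gaussian and free semicircular families are invariant under orthogonal changes of basis. In an eigenbasis of $\mathcal Q$, the remaining part of $X$ has $v\le s^{25}$.

By \eqref{bbh} with $x=|\log h|$, the spectrum of $\mathbb X(\alpha)$ lies w.o.p. within $O_\lo(\beta^{1/2}s^{12})\ll s^2$ of that of $\mathbb X_{\rm free}(\alpha)$. We apply this to an $h$-net of values of $\alpha$. Then $\mathbb X(\alpha)$ is invertible for every $\alpha\in[\alpha_0,1/h]$, which means that $\mathbb B-\beta X^2\le\alpha_0$. By \eqref{uK},
$$\eta_0|B(u)|\le\alpha_0\|u\|_K^2+\beta\|K(H+W)u\|^2\lo\eta_0s^{1/64}.$$
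This proves the proposition. \qed

\section{Proofs of the main results}\label{s5}

We restrict $h$ to the values $n^{-1/4}$, $n\in\mathbb N^*$. For every large eigenvalue $\lambda$, one of these values satisfies $h^2\lambda=1+O(h^2)$. The probabilities $O(h^\infty)$ are summable. By the Borel--Cantelli lemma, the conclusion of Proposition \ref{iso} almost surely holds for all small $h$, for each of the countably many families $(b_{ik})$ used below.

\subsection{A cancellation on the boundary}

Fix a nonzero $\mathcal K_0\in\mathcal C_c^\infty((0,1))$ with $\mathcal K_0\ge0$. For odd $n\ge3$, let $\mathcal K$ be one of the functions $\mathcal K_0(\rho)\cos n\varphi$ and $\mathcal K_0(\rho)\sin n\varphi$ on $\R^2$. Let $\Xi$ belong to a countable $\mathcal C^1$-dense family of real test functions on $\R^2$.

\begin{lemma}\label{bdry}
Almost surely, uniformly over the real eigenfunctions $\phi$ of Lemma \ref{red},
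$$I:=\int_{\partial\Omega}\Xi(hz)\,\partial_\nu\phi\ (\mathcal K*\phi)\,d\Hn\longrightarrow0\qquad\text{as }h\to0 .$$
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the Hilbert space of real $H^1$ solutions of the flat equation in the half-disk of radius $4$ that vanish on $\{y=0\}$. Rotate the half-disk by an angle $\alpha$, and extend $v\in\mathcal S$ by zero. The value $(\mathcal K*v)(0)$ is then a functional of the form
$$\Lambda_\alpha(v)=\cos(n\alpha)\Lambda^1(v)+\sin(n\alpha)\Lambda^2(v).$$

By uniqueness for the Cauchy problem, the functionals $v\mapsto\int k(x)\partial_yv(x,0)\,dx$, with $k\in\mathcal C_c^\infty((-1,1))$, are dense in the dual of $\mathcal S$. Given a rational $\delta>0$, we can thus approximate $\Lambda_\alpha$ within $\delta$ by means of $k_\alpha=\cos(n\alpha)k^1+\sin(n\alpha)k^2$.

The solution $v_0=\frac12J_1(\rho)\sin\varphi$ satisfies $\partial_yv_0(x,0)=\mathcal J(x)$. It also satisfies $\Lambda_\alpha(v_0)=0$, because $n$ is odd and at least $3$. Hence $\int k_\alpha\mathcal J=O(\delta)$.

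Let $\ell_i=x_{i+1}-x_i$, and let $\alpha_i$ be the direction of the tangent to $\partial\Omega'$ at $x_i$. Set
$$b_{ik}=\Xi(h\gamma(x_i))\,\ell_i\ell_k\,k_{\alpha_i}(x_k-x_i)-\ell_i\delta_i\mathbf 1_{i=k},$$
where $\delta_i$ is chosen so that \eqref{zero} holds. Since $\ell\to0$, one has $\delta_i=O(\delta)+o(1)$.

We claim that $I=-B(u)+O(\delta)+o(1)$. Cut the boundary into unit pieces by a smooth partition of unity. Around each piece, take a half-disk of radius $6$ in the coordinates $(x,y)$. There, the map onto $\Omega$ has differential within $O_\lo(\eps^{0.03})$ of a rotation. So $\tilde\phi$ differs in $H^1$ from a flat solution $v$ by $O_\lo(\eps^{0.03})$ times its local norm.

We may therefore replace $\tilde\phi$ by $v$ in $e_i$ and in $\mathcal K*\phi$. We may also do so in the integral of $\partial_\nu\phi$ against a Lipschitz function, since Green's formula expresses this integral through $\phi$ and $\nabla\phi$ in the interior. The function $v$ is smooth, with bounds in terms of its $H^1$ norm. For $v$, the claim follows from the choice of $k_\alpha$ and the convergence of Riemann sums. Finally, the squares of the local norms have a bounded sum by Lemma \ref{mult}(3), and $\|u-\tilde\phi\|_{H^1}\lo\eps$. This proves the claim.

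Proposition \ref{iso} gives $B(u)\to0$, and $\delta$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{s52}

We return to the undilated domain. Take a sequence of real normalized eigenfunctions $\phi$, extended by zero. By Lemma \ref{mult}(3), $h\partial_\nu\phi$ is bounded in $L^2(\partial\Omega)$. After extraction, the sequence has a semiclassical measure $\mu$, and its boundary measures converge to a measure $\mu_\partial$. One has $h\|\nabla\phi\|\to1$ and
$$(\Delta+\lambda)\phi=-\partial_\nu\phi\,d\Hn\quad\text{in }\R^2 .$$
Thus $(h^2\Delta+1)\phi=O(h^{1/2})$ in the semiclassical space $H_h^{-1}$, and $\mu$ is a probability measure on $\overline\Omega\times\mathbb S^1$.

Let $\mathcal K_h=\widehat{\mathcal K}(hD)$, which is a real antisymmetric convolution operator. Then
$$h\langle[\Delta,\Xi]\mathcal K_h\phi,\phi\rangle=-\int_{\partial\Omega}h\partial_\nu\phi\,\big(\Xi\,\mathcal K_h\phi+\mathcal K_h(\Xi\phi)\big)=-2I+O(h^{1/2}).$$
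By Lemma \ref{bdry}, $\int(\xi\cdot\nabla\Xi)\,\widehat{\mathcal K}(\xi)\,d\mu=0$. On $\mathbb S^1$, the function $\widehat{\mathcal K}$ is a nonzero multiple of $\cos n\varphi$ or $\sin n\varphi$, because $J_n>0$ on $(0,1)$.

Let $\mu^{(n)}$ be the projection of $e^{\ii n\varphi}\mu$ to $\R^2\simeq\mathbb C$. We have shown that
$$\partial_z\mu^{(n+1)}+\partial_{\bar z}\mu^{(n-1)}=0\quad\text{in }\mathcal D'(\R^2),\qquad n=3,5,7,\dots$$
Taking Fourier transforms gives $\bar\zeta^N\widehat{\mu^{(2+2N)}}=(-\zeta)^N\widehat{\mu^{(2)}}$ for all $N$. These transforms are real analytic. So each homogeneous Taylor term of $\widehat{\mu^{(2)}}$ at the origin is divisible by $\bar\zeta^N$ for every $N$. Hence $\mu^{(2)}=0$, and then $\mu^{(n)}=0$ for all even $n\ne0$. The odd coefficients vanish because $\phi$ is real. Therefore $\mu=\mu^{(0)}\otimes d\varphi/2\pi$.

We now pass to the limit in the Rellich identity. This is allowed because $\int|\xi|^2d\mu=\lim h^2\|\nabla\phi\|^2$. For every smooth field $X$, we obtain
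$$\int_{\partial\Omega}X\cdot\nu\,d\mu_\partial=2\int DX\xi\cdot\xi\,d\mu=\int\operatorname{div}X\,d\mu^{(0)} .$$
So $\nabla\mu^{(0)}=-\nu\mu_\partial$ is a finite measure carried by $\partial\Omega$. It follows that $\mu^{(0)}$ is a $BV$ function, constant in $\Omega$ and zero outside. Thus $\mu^{(0)}=\mathbf 1_\Omega/|\Omega|$, and consequently $\mu_\partial=\Hn/|\Omega|$. The limits do not depend on the subsequence. This proves Theorem \ref{main} and Theorem A. \qed

\subsection{Proof of Corollary B}

By (QUEB), $\mu_j(\Gamma)\to\Hn(\Gamma)/|\Omega|$. If some $\mu_j(\Gamma)$ were zero, the extension of $\phi_j$ by zero would be analytic across $\Gamma$, which is impossible. This proves the first claim.

For the second, the upper bound follows from (QUEB). Let $\tilde a$ be the Rellich density. By the Rellich identity, $\int\tilde a\,d\mu_j=LM\Hn(\partial\Omega)/|\Omega|$ for all $j$. Given $\delta>0$, (QUEB) allows us to cut $\partial\Omega$ into arcs $I_1,\dots,I_N$ with $\mu_j(I_k)\le\delta$ for all $j$ and $k$.

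We define $a$ on these arcs in turn, starting with $j_1=1$. By weak-star approximation, choose on $I_k$ a step function with values $\pm M$ and the same integral as $\tilde a$, such that $|\int_{I_k}(a-\tilde a)\,d\mu_j|\le\delta/N$ for $j\le j_k$. By (QUEB), there is $j_{k+1}>j_k$ such that the same bound holds for $j>j_{k+1}$. Each $j$ violates the bound on at most one arc. Hence $|\int(a-\tilde a)\,d\mu_j|\le(1+2M)\delta$ for all $j$. \qed

\section{Conclusion and further comments}\label{s6}

\begin{itemize}
\item \textbf{Regularity.} The normal to our domains has modulus of continuity $\exp(-c(\log\log(1/r))^2)$. These domains lie outside the $\mathcal C^{1,1}$ or convex classes considered in \cite{PTZ}, and we do not settle the existence of QUE domains in those classes. The slow decay of the roughness is used in an essential way: it makes the slopes at the scales $h$ and $h^{1/100}$ comparable.
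\item \textbf{Higher dimensions.} The argument is given in the plane only. Section \ref{s4} depends little on the dimension, but Lemma \ref{graze} would require a different shadowing construction.
\item \textbf{Measurable sensors.} We prove convergence of $\mu_j$ against continuous functions, hence against step functions. We prove neither convergence against all bounded measurable densities nor the property (UB) of \cite{PTZ}.
\end{itemize}

\end{document}
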